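\documentclass{amsart}
\usepackage{amssymb}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{defn}[1]{\par\medskip\noindent\textbf{#1.}\ }{\par\medskip}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Proj}{Proj}
\title[Birationally rigid $\Q$-Fano $3$-folds]
{Classification of birationally rigid prime $\Q$-Fano $3$-folds
with $h^0(-K)\ge 3$ or $(-K)^3>\frac32$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a birationally rigid Fano $3$-fold with arbitrary terminal
singularities, whose class group is generated by $-K_X$. We prove the
following:
\begin{enumerate}
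\item if $h^0(-K_X)\ge3$, then $X$ is a weighted complete intersection
of codimension at most $2$, and exactly ten families occur;
\item if $(-K_X)^3>\frac32$, then $X$ is a sextic double solid, a
quintic in $\PP(1^4,2)$, a quartic, a double quadric, or an
intersection of a quadric and a cubic;
\item if $X$ has a point of index $r\ge3$, then $(-K_X)^3<2(r+6)/r^2$.
\end{enumerate}
The first two statements are converses to the rigidity theorems of
Iskovskikh, Manin, Pukhlikov, Corti and Reid.
\end{abstract}

\maketitle

\section{Introduction}

The varieties studied in this paper are the following.

\begin{defn}{Definition 0.0 (Birationally rigid prime $\Q$-Fano $3$-fold)}
A \emph{$\Q$-Fano $3$-fold} is a projective $3$-fold $X$ with
$\Q$-factorial terminal singularities, Picard number $1$ and $-K_X$
ample. It is \emph{prime} if the Weil divisor class group $\Cl X$ is
generated by $-K_X$. It is \emph{birationally rigid} if every Mori
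fibre space birational to $X$ has total space isomorphic to $X$.
\end{defn}

Many such $3$-folds are known. Iskovskikh and Manin [IM] proved the
rigidity of smooth quartics, Iskovskikh [Is] that of smooth sextic
double solids and double quadrics, and Iskovskikh and Pukhlikov [IPu]
that of a general $X_{2,3}\subset\PP^5$. Corti, Pukhlikov and Reid
[CPR] added the general members of the $95$ families of weighted
hypersurfaces, and Cheltsov and Park [CP] all their quasi-smooth
members.

The converse problem is to find all birationally rigid $\Q$-Fano
$3$-folds. It has been studied one family at a time, for quasi-smooth
$3$-folds with known equations: by Okada [O1] in codimension $2$, by
Brown and Zucconi [BZ] and Abban and Okada [AO] in codimension $3$, and
by Campo [Ca] and Okada [O2] for certain families in codimension $4$.
Abban and Okada asked whether rigidity forces the codimension to be
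small [AO, Question 1.3]. The difficulty is that $\Q$-Fano $3$-folds
are not classified. There are tens of thousands of candidate Hilbert
series, mostly of high codimension and without known equations.
The closest results which need no equations are those of Alexeev [Al],
who constructs Gorenstein models when the anticanonical image is
$3$-dimensional, and of Takagi [Ta], who lists the links from a certain
type of singular point when the Gorenstein index is $2$ and
$h^0(-K_X)\ge4$.

We solve the converse problem for prime $X$ with $h^0(-K_X)\ge3$ or
$(-K_X)^3>\frac32$. Nothing is assumed about the codimension, the type
of the terminal points, or generality.

The argument runs as follows. On a rigid $X$, a linear subsystem of
$|-mK_X|$ with a maximal singularity can be moved into $|-kK_X|$ for
some $k<m$, so it cannot be large. Applied to a divisor of minimal
discrepancy over a singular point, this bounds the Hilbert function of
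$X$ by local data. The bound leaves only two unwanted possibilities,
namely Gorenstein index $2$ with degree $2$, or with degree $\frac52$
and $h^0(-K_X)<4$. For these we play the two-ray game of Takeuchi [Tk],
in the form given by Takagi [Ta]. Its numerical equations exclude
degree $2$, and a comparison of Euler characteristics on its two sides
gives $h^0(-K_X)=4$ in degree $\frac52$. Finally, unique factorization
in the anticanonical ring turns Hilbert series into equations.

\begin{stmt}{Main Theorem (see Sections 4 and 5)}
Let $X$ be a birationally rigid prime $\Q$-Fano $3$-fold. Assume that
$h^0(-K_X)\ge3$ or $(-K_X)^3>\frac32$. Then $X$ is one of the weighted
complete intersections in the table below. Conversely, a general member
of each of the ten families is a birationally rigid prime $\Q$-Fano
$3$-fold.
\end{stmt}

\begin{defn}{Notation for the table}
Subscripts are the degrees of the equations. An entry $r$ in the basket
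stands for a point $\frac1r(1,1,r-1)$. In Nos.~2 and 5 the second form
is a degeneration of the first.
\end{defn}

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|c|c|c|}
\hline
No. & $X$ & $(-K_X)^3$ & $h^0(-K_X)$ & basket\\ \hline
1 & $X_{2,3}\subset\PP^5$ & $6$ & $6$ & none\\ \hline
2 & $X_4\subset\PP^4$ or $X_{2,4}\subset\PP(1^5,2)$ & $4$ & $5$ & none\\ \hline
3 & $X_5\subset\PP(1^4,2)$ & $5/2$ & $4$ & $2$\\ \hline
4 & $X_6\subset\PP(1^4,3)$ & $2$ & $4$ & none\\ \hline
5 & $X_6\subset\PP(1^3,2^2)$ or $X_{3,6}\subset\PP(1^3,2^2,3)$ & $3/2$ & $3$ & $2,2,2$\\ \hline
6 & $X_7\subset\PP(1^3,2,3)$ & $7/6$ & $3$ & $2,3$\\ \hline
7 & $X_8\subset\PP(1^3,2,4)$ & $1$ & $3$ & $2,2$\\ \hline
8 & $X_9\subset\PP(1^3,3,4)$ & $3/4$ & $3$ & $4$\\ \hline
9 & $X_{10}\subset\PP(1^3,3,5)$ & $2/3$ & $3$ & $3$\\ \hline
10 & $X_{12}\subset\PP(1^3,4,6)$ & $1/2$ & $3$ & $2$\\ \hline
\end{tabular}
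\end{center}
\medskip

In this range, then, the question of Abban and Okada has a positive
answer, with the optimal bound $2$ for the codimension. The next two
results hold for every birationally rigid prime $\Q$-Fano $3$-fold $X$.

\begin{stmt}{Theorem A (see Corollary 5.2)}
Either $(-K_X)^3\le\frac32$, or $(-K_X)^3\in\{2,\frac52,4,6\}$. If $X$
is not Gorenstein and $(-K_X)^3>\frac32$, then $X$ is a quintic in
$\PP(1^4,2)$.
\end{stmt}

\begin{stmt}{Theorem B (see Corollary 2.3)}
If $X$ has a point of index $r\ge3$, then $(-K_X)^3<2(r+6)/r^2$.
\end{stmt}

\begin{defn}{Remark}
\begin{enumerate}
\item We do not classify the $3$-folds with $h^0(-K_X)\le2$ and
$(-K_X)^3\le\frac32$, nor the non-prime ones. Some hypothesis is needed
for the bound on the codimension, since rigid examples of codimension
$3$ and $4$ exist [AO], [O2].
\item A special member of a family in the table need not be rigid [CM].
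\end{enumerate}
\end{defn}

\begin{defn}{Notation and Conventions}
\begin{enumerate}
\item The ground field is $\C$. We use [KM] for the minimal model
program (MMP) and for the Kawamata--Viehweg vanishing theorem.
\item We put $R=\bigoplus_{m\ge0}R_m$ with $R_m=H^0(X,-mK_X)$, and
\[
d=(-K_X)^3,\qquad h_m=\dim R_m,\qquad h=h_1,\qquad \Delta_m=h_m-h_{m-1}.
\]
\item For a prime divisor $F$ over $X$, $a_F$ is its discrepancy. For a
local section $s$ of $-mK_X$, $v_F(s)$ is the coefficient of $F$ in the
pull-back of the divisor of $s$, and $v_F(0)=\infty$. We put
\[
V_m(F)=\{s\in R_m\mid v_F(s)>m\,a_F\}.
\]
\end{enumerate}
\end{defn}

\section{Preliminaries}

\begin{stmt}{Theorem 1.0 (Terminal singularities)}
Let $(X,P)$ be a singular terminal $3$-fold point of index $r$.
\begin{enumerate}
\item If $r=1$, it is a hypersurface singularity.
\item If $r>1$, it is analytically the quotient of a hypersurface
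$\{\varphi=0\}\subset\C^4$ by $\Z/r$. The group acts diagonally with
weights $\wt x_i$ modulo $r$, the function $\varphi$ is semi-invariant,
and its part $\varphi_0$ of lowest weight satisfies one of the
following:
\begin{itemize}
\item[(i)] $\wt(x_1,\dots,x_4)=(a,r-a,1,r)$ and $\wt\varphi_0=r$, where
$1\le a\le r/2$ and $a$ is prime to $r$;
\item[(ii)] $r=4$, $\wt(x_1,\dots,x_4)=(1,3,1,2)$ and
$\wt\varphi_0=2$. Here we put $a=1$.
\end{itemize}
The basket of $P$ consists of points $\frac1r(1,a,r-a)$, together with
points $\frac12(1,1,1)$ in case \textup{(ii)}.
\item Some prime divisor with centre $P$ has discrepancy $1/r$.
\end{enumerate}
\end{stmt}

\begin{proof}
Parts (1) and (2) are read off from the normal forms in [Mo] and
[R, \S6]; quotient singularities are the case $\varphi=x_4$ of (i).
Part (3) is [Ka1] for $r>1$ and [Ma] for $r=1$.
\end{proof}

In the situation of (2) we say that $P$ has \emph{type} $(r,a)$.

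\begin{stmt}{Theorem 1.1 (Riemann--Roch)}
Let $X$ be a $\Q$-Fano $3$-fold, and write its basket as
$\{\frac1{r_i}(1,-1,b_i)\}$. Then $\sum(r_i-1/r_i)<24$, and for $m\ge1$
\begin{equation}
\Delta_m=2+\frac{m^2d}2-\sum_i
\frac{\overline{mb_i}\,(r_i-\overline{mb_i})}{2r_i},\tag{1-1}
\end{equation}
where the bar denotes the residue modulo $r_i$. In particular
\begin{equation}
\Delta_m>\frac{m^2d}2-2.\tag{1-2}
\end{equation}
\end{stmt}

\begin{proof}
See [Ka2] for the first inequality. Formula (1-1) is [R, \S10] combined
with vanishing. Its $i$-th term is at most
$r_i/8\le\frac16(r_i-1/r_i)$, which gives (1-2).
\end{proof}

\begin{stmt}{Theorem 1.2 (Gorenstein $3$-folds)}
Let $X$ be a Gorenstein prime $\Q$-Fano $3$-fold, so that $d=2h-6$ and
$h\ge4$.
\begin{enumerate}
\item If $h=4,5,6$, then $X$ is as in No.~$4,2,1$ of the table
respectively.
\item If $X$ is smooth and $h\ge7$, then $X$ is not birationally rigid.
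\end{enumerate}
\end{stmt}

\begin{proof}
For (1) see [Mu] and [KP, \S4]. In (2) the genus is $h-2$. In genus $5$
the $3$-fold is birational to a conic bundle, in genus $8$ to a cubic,
and in genus $7,9,10,12$ to $\PP^3$; see [IPr]. In genus $6$
non-rigidity is proved in [DK, \S4].
\end{proof}

\begin{stmt}{Lemma 1.3 (Flops and flips)}
Let $Y\dashrightarrow Y^+$ be the flop or the flip of an extremal ray
of a projective $\Q$-factorial terminal $3$-fold. Let $D$ be a
$\Q$-divisor with strict transform $D^+$. Then
\[
(-K_{Y^+})(D^+)^2\le(-K_Y)D^2.
\]
For a flop equality holds. For a flip it holds only if $D^+$ is trivial
on the flipped curves.
\end{stmt}

\begin{proof}
This is the computation of [Ta, Lemma 3.2 (3), (4)]. A triple product
is unchanged if one factor is pulled back from the base of the small
contraction. For a flop, $K_Y$ is such a factor. For a flip,
$D+\lambda K_Y$ is one for a unique $\lambda$. Hence $(-K)D^2$ drops by
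$\lambda^2$ times $(-K_Y)^3-(-K_{Y^+})^3$, and the latter number is
positive by loc.\ cit.
\end{proof}

\section{The Hilbert function of a birationally rigid $3$-fold}

From now on $X$ is a birationally rigid prime $\Q$-Fano $3$-fold. The
first lemma is a form of the Noether--Fano method; compare [Al] and
[Co].

\begin{stmt}{Lemma 2.0}
Let $\mathcal L\subset|-mK_X|$ be a linear system without fixed
components such that $(X,\frac1m\mathcal L)$ is not canonical. Then
$\dim\mathcal L\le\dim|-kK_X|$ for some $k<m$.
\end{stmt}

\begin{proof}
Take a resolution $W\to X$ on which the transform of $\mathcal L$ is
free and on which a divisor of negative discrepancy appears. Let
$\Theta$ be $\frac1{3m}$ times the sum of three general members of the
transform. Then $(W,\Theta)$ is terminal, and $K_W+\Theta\sim_\Q D$,
where $D$ is exceptional over $X$ and not effective. Run a
$(K_W+\Theta)$-MMP.

Suppose that it ends with a minimal model. On a common resolution the
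pull-back $\widetilde D$ of $D$ then satisfies
$\widetilde D\sim_\Q N+G$, with $N$ nef and $G\ge0$. Intersecting with
the pull-back of $(-K_X)^2$ shows that $G$ is exceptional over $X$. So
$\widetilde D-G$ is exceptional and nef. By the negativity lemma it is
anti-effective, hence zero. This contradicts the choice of $D$.

Thus the MMP ends with a log Mori fibre space $(W',\Theta')$. The
components of $\Theta$ are nef, so none of them is contracted. Hence
$W'$ is terminal, and it is a Mori fibre space. By rigidity
$W'\simeq X$. The transform of $\mathcal L$ lies in some $|-kK_{W'}|$,
and $k<m$ because $-(K_{W'}+\Theta')$ is ample.
\end{proof}

\begin{stmt}{Proposition 2.1}
For every exceptional prime divisor $F$ over $X$ and every $m\ge1$,
\[
\dim V_m(F)\le\max_{0\le k<m}h_k .
\]
\end{stmt}

\begin{proof}
We may assume that $V_m(F)\ne0$. If its linear system has a fixed
component, this component lies in $|-jK_X|$ for some $j\ge1$, and
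division by it embeds $V_m(F)$ in $R_{m-j}$. Otherwise Lemma 2.0
applies.
\end{proof}

Define numbers $w_{r,a}(m)$ by
\[
\sum_{m\ge0}w_{r,a}(m)t^m=\frac1{(1-t)(1-t^a)(1-t^{r-a})(1-t^r)} .
\]
We have $w_{r,a}(1)=1$ for $a\ge2$, and
$w_{r,a}(r)=\lfloor r/a\rfloor+4$ for $r\ge3$. For $a=1$ the values at
$m=1,2,\dots$ begin as follows:
\begin{equation}
\begin{array}{c|c|c|c}
r=2&r=3&r=4&r\ge5\\ \hline
3,\ 7&2,\ 4,\ 7,\ 11&2,\ 3,\ 5&2,\ 3,\ 4
\end{array}\tag{2-1}
\end{equation}

\begin{stmt}{Theorem 2.2}
If $X$ has a point $P$ of type $(r,a)$, then for every $m\ge1$
\[
h_m-\max_{0\le k<m}h_k\le w_{r,a}(m).
\]
\end{stmt}

\begin{proof}
Let $\cO^\sharp$ be the analytic local ring of the hypersurface in
Theorem 1.0 (2). It is graded by $\Z/r$. The residue form which
generates its canonical module has character
$\sum\wt x_i-\wt\varphi_0\equiv1$. So local sections of $-mK_X$ are
identified with elements of $\cO^\sharp$ of character $m$.

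Choose $F$ with centre $P$ and $a_F=1/r$, and extend $rv_F$ to a
valuation $\nu$ of $\cO^\sharp$. If $s\ne0$ has character $m$, then
$\operatorname{div}(s)+mK_X$ is Cartier at $P$. Hence $v_F(s)-ma_F$ is
an integer, that is, $\nu(s)\equiv m\pmod r$. Now $\nu(x_i)>0$, and
$\wt x_i$ is the least positive integer in its residue class. Therefore
$\nu(x_i)\ge\wt x_i$, and every element of weight greater than $m$ has
$\nu>m$.

The graded ring of the weight filtration of $\cO^\sharp$ is
$\C[x_1,\dots,x_4]/(\varphi_0)$. In both cases (i) and (ii) its Hilbert
series is $1/\bigl((1-t)(1-t^a)(1-t^{r-a})\bigr)$. Summing the
coefficients in degrees $m,m-r,m-2r,\dots$, we see that the elements of
weight greater than $m$ have codimension $w_{r,a}(m)$ among the
elements of character $m$. So $\dim V_m(F)\ge h_m-w_{r,a}(m)$, and
Proposition 2.1 gives the result.
\end{proof}

\begin{stmt}{Corollary 2.3}
If $X$ has a point of type $(r,a)$ with $r\ge3$, then
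\[
d<\frac{2(\lfloor r/a\rfloor+6)}{r^2}\qquad\text{and}\qquad d\le\frac32 .
\]
\end{stmt}

\begin{proof}
Suppose that the first inequality fails. Then $d\ge16/r^2$. For
$0\le k<r-1$, the mean of $j^2$ over $k<j\le r-1$ is at least
$r(2r-1)/6\ge r^2/4$. Summing (1-2) over these $j$ gives
$h_{r-1}>h_k$. Theorem 2.2 now yields
$\Delta_r\le\lfloor r/a\rfloor+4$, contrary to (1-2).

For $r\ge4$ we get $d<\frac54$. It remains to exclude $d>\frac32$ when
all indices are at most $3$. In this case (1-2) gives $\Delta_2>1$ and
$\Delta_3>0$, so $h_3$ is the largest of $h_0,\dots,h_3$. Hence
$\Delta_4\le11$ by (2-1). But the basket has at most $8$ points of
index $3$, so (1-1) gives $\Delta_4\ge2+8d-\frac83>11$.
\end{proof}

\begin{stmt}{Corollary 2.4}
If $X$ is Gorenstein, then it is as in No.~$1$, $2$ or $4$ of the table.
\end{stmt}

\begin{proof}
By Theorem 1.2 it is enough to show that $h\le6$ when $X$ has a
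singular point $P$. Choose $F$ with centre $P$ and $a_F=1$. The sections
of $-K_X$ lying in $\fm_P^2$ belong to $V_1(F)$, and
$\dim\cO_P/\fm_P^2=5$. So $h-5\le h_0=1$ by Proposition 2.1.
\end{proof}

\begin{stmt}{Corollary 2.5}
Assume that $X$ has Gorenstein index $2$ and $d>\frac32$. Then $h\ge1$,
$d\in\{2,\frac52\}$, and every point of index $2$ has the form
\begin{equation}
\{xy+z^2+u^n=0\}/\Z_2(1,1,1,0),\qquad n\ge1.\tag{2-2}
\end{equation}
\end{stmt}

\begin{proof}
The basket has $N\le15$ points, and (1-1) gives
$h=3+\frac d2-\frac N4$ and $\Delta_2=2+2d$. Thus $h\ge1$ and
$2d\in\Z$. Theorem 2.2 gives $2+2d\le7$.

At a point of index $2$ use coordinates $x,y,z,u$ of weights $1,1,1,2$,
and write $\varphi_0=q(x,y,z)+cu$. If $c\ne0$, we have (2-2) with
$n=1$. If $c=0$ and $q$ has rank $3$, the equivariant splitting lemma
gives (2-2).

In the remaining case $\varphi_0=\ell_1\ell_2$ is a product of linear
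forms in $x,y,z$. With $\nu$ as in the proof of Theorem 2.2, the
equation $\varphi=0$ gives $\nu(\ell_1\ell_2)\ge4$. Both $\nu(\ell_i)$
are odd, so we may assume that $\nu(x)\ge3$. Modulo elements with
$\nu>2$, the invariant functions are then spanned by $1,u,y^2,yz,z^2$.
Proposition 2.1 gives $2+2d\le5$, a contradiction.
\end{proof}

\section{The two-ray game in Gorenstein index $2$}

\begin{stmt}{Theorem 3.0}
If $X$ has Gorenstein index $2$ and $d>\frac32$, then $d=\frac52$ and
$h=4$.
\end{stmt}

The proof occupies this section. Fix a point $P$ of index $2$. By
Corollary 2.5 it is of the kind treated in [Ta], and we use the same
extraction: let $f\colon Y\to X$ be the blow-up of (2-2) with weights
$\frac12(1,1,1,2)$. The charts show that $Y$ is terminal, that $2K_Y$
and the exceptional divisor $E$ are Cartier, and that
$K_Y=f^*K_X+\frac12E$. The surface $E$ is $\PP^2$ if $n=1$, and is the
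cone $\{xy+z^2=0\}\subset\PP(1,1,1,2)$ if $n\ge2$. In both cases
\[
h^0(\cO_E(1))=3,\qquad h^0(\cO_E(2))=6,
\]
the sheaf $\cO_E(2)$ is very ample, and $\cO_E(m)$ has no higher
cohomology for $m\ge0$.

Put $A=-K_Y$. Then $\cO_Y(mA)|_E=\cO_E(m)$, the $3$-fold $Y$ is
$\Q$-factorial with $\Cl Y=\Z A\oplus\Z E$, and
\begin{equation}
\delta:=A^3=d-\tfrac12\in\{\tfrac32,2\},\qquad A^2E=1,\qquad AE^2=-2.
\tag{3-1}
\end{equation}
Every section of $-K_X$ has $v_E\ge\frac12$, so $h^0(Y,A)=h$.

\begin{stmt}{Claim 3.1}
The divisor $A$ is nef and big. If $d=\frac52$, then
$H^0(Y,2A)\to H^0(\cO_E(2))$ is surjective.
\end{stmt}

\begin{proof}
The space $H^0(Y,2A)$ consists of the sections of $-2K_X$ vanishing at
$P$, so it has dimension at least $h_2-1$. The kernel of the
restriction to $E$ is $V_2(E)$, which has dimension at most $h$ by
Proposition 2.1. The image therefore has dimension at least
$\Delta_2-1=1+2d$. This proves the second assertion.

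For both values of $d$ the image has codimension at most $1$. Since
$\cO_E(2)$ is very ample, the base scheme of $|2A|$ meets $E$ in at most
one reduced point. A curve $C$ with $A\cdot C<0$ would lie in this base
scheme and not in $E$, so $E\cdot C\le1$. But then
\[
A\cdot C=-K_X\cdot f(C)-\tfrac12E\cdot C\ge\tfrac12-\tfrac12=0 .
\]
So $A$ is nef, and it is big by (3-1).
\end{proof}

Let $g\colon Y\to Z$ be the anticanonical model. Then $Z$ is canonical,
$g$ is crepant, and $2K_Z$ is Cartier. The map $g$ is finite on $E$,
and every curve contracted by $g$ meets $E$. A surface contracted to a
point would thus meet $E$ in a curve, which is impossible. So the
fibres of $g$ have dimension at most $1$. There are two cases.

\begin{defn}{Case 1}
The morphism $g$ contracts a prime divisor $E'$ to a curve.
\end{defn}

\begin{defn}{Case 2}
The morphism $g$ is small or an isomorphism. The two-ray game then
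gives a diagram
\[
X\xleftarrow{\ f\ }Y\dashrightarrow Y'\xrightarrow{\ f'\ }X',
\]
in which the middle map is at most one flop followed by a possibly
empty sequence of flips, and $f'$ is a Mori contraction which is not
small. By rigidity $f'$ is divisorial and $X'\simeq X$. Let $E'$ be its
exceptional divisor, and let $c\ge\frac12$ be the discrepancy of $E'$
over $X'$. The transform of $E$ is positive on each successive ray
[Ta, Lemma 3.2 (2) and its proof], so it differs from $E'$. We identify
$\Cl Y$ with $\Cl Y'$.
\end{defn}

\begin{stmt}{Claim 3.2}
We have $d=\frac52$. In Case $1$, $E'\sim A-2E$. In Case $2$,
$E'\sim A-E$, $c=\frac12$, and no flip occurs.
\end{stmt}

\begin{proof}
Write $E'\sim\alpha A-\beta E$ with $\alpha,\beta\in\Z$. The image of
$E'$ in $X$ is a member of $|-\alpha K_X|$, so $\alpha\ge1$.

In Case 1, $0=A^2E'=\alpha\delta-\beta$. Over a general point of
$g(E')$, a transversal slice of $g$ is the minimal resolution of a Du
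Val point. A component $l$ of the fibre therefore satisfies
$\beta(E\cdot l)=-E'\cdot l\le2$. As $E\cdot l\ge1$, the integer
$\beta=\alpha\delta$ is at most $2$. By (3-1) this forces $\alpha=1$
and $\beta=\delta=2$.

In Case 2, the pair $A,E'$ is also a basis of $\Cl Y$, because $X'$ is
prime. So $\beta=\pm1$, and $\beta=1$ since $E'$ is not big. Put
$H={f'}^*(-K_{X'})=A+cE'$. Let $\widetilde A$ and $\widetilde H$ be the
pull-backs of $A$ from $Y$ and of $H$ from $Y'$ to a common resolution.
Both are nef. The difference $\widetilde H-\widetilde A$ is effective,
since discrepancies do not decrease from $Y$ to $X'$. Hence
\[
\delta+\tfrac12=\widetilde H^3\ge\widetilde A^2\widetilde H
=\delta+c(\alpha\delta-1).
\]
Thus $\alpha\delta\le2$, so $\alpha=1$ and $H=(1+c)A-cE$.

On $Y'$ we have $(-K_{Y'})H^2=H^3=\delta+\frac12$. Computing the same
product on $Y$ by (3-1), and using Lemma 1.3, we obtain
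\begin{equation}
\tfrac12\le2c(\delta-1)-c^2(4-\delta).\tag{3-2}
\end{equation}
The inequality is strict if there is a flip, because $H$ is positive on
the last flipped curves. For $\delta=\frac32$ the right side of (3-2)
is at most $\frac1{10}$. For $\delta=2$ it equals
$\frac12-2(c-\frac12)^2$. The claim follows.
\end{proof}

\begin{stmt}{Claim 3.3}
For $m\gg0$ the map $H^0(Y,mA)\to H^0(\cO_E(m))$ is surjective.
\end{stmt}

\begin{proof}
By Claims 3.1 and 3.2, $g$ embeds $E$ in $Z$. Let
$\mathcal N\subset\cO_E(1)$ be the image of $g_*\cO_Y(A)=\cO_Z(-K_Z)$.
Since $-2K_Z$ is an ample Cartier divisor, Serre vanishing reduces the
claim to the equality $\mathcal N=\cO_E(1)$. This holds wherever $K_Z$
is Cartier. Suppose that it fails at a point $o\in E$, which then has
index $2$ on $Z$. Trivialize $2K_Z$ near $o$, and let
\[
Z^\sharp=\operatorname{Spec}\bigl(\cO_Z\oplus\cO_Z(-K_Z)\bigr)
\]
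be the index one cover of the germ $(Z,o)$. It is \'etale outside $o$,
since a canonical $3$-fold has only finitely many non-Gorenstein
points.

The normalized pull-back $Y^\sharp$ of $Y$ is \'etale over $Y$ in
codimension $1$, so it is terminal. It is crepant over $Z^\sharp$, with
fibres of dimension at most $1$. Hence no crepant divisor is centred at
the closed point of $Z^\sharp$. By Reid's theorem [KM, \S5.3], a
canonical point of index one with this property is smooth or compound
Du Val. So $Z^\sharp$ embeds equivariantly in its tangent space with
codimension at most $1$. The covering involution has an isolated fixed
point on $Z^\sharp$, so its fixed subspace has dimension at most $1$.
Dually,
\[
\dim\ \fm_{Z,o}\big/\bigl(\fm_{Z,o}^2+\cO_Z(-K_Z)\cdot\cO_Z(-K_Z)\bigr)\le1 .
\]
Restricting to $E$ and writing $\fm=\fm_{E,o}$, we get
\begin{equation}
\dim\ \fm/(\fm^2+\mathcal N\cdot\mathcal N)\le1.\tag{3-3}
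\end{equation}

If $o$ is a smooth point of $E$, then $\mathcal N\subset\fm\,\cO_E(1)$.
So $\mathcal N\cdot\mathcal N\subset\fm^2$, and the left side of (3-3)
is $2$. Let $o$ be the vertex of the cone. Then
$\cO_E(1)/\fm\,\cO_E(1)$ has basis $x,y,z$, and $\fm/\fm^2$ is the
$5$-dimensional space of quadratic forms modulo $xy+z^2$. By Nakayama's
lemma $\mathcal N$ spans at most $2$ dimensions of the former space.
So $\mathcal N\cdot\mathcal N$ spans at most $3$ dimensions of the
latter. This again contradicts (3-3).
\end{proof}

\begin{proof}[Proof of Theorem 3.0]
It remains to compute $h$. Let $(Y^+,E^+,f^+)$ be $(Y,E,f)$ in Case 1
and $(Y',E',f')$ in Case 2, and put $A^+=-K_{Y^+}$. By Claim 3.2, $A^+$
is the pull-back of $-K_Z$, and $A^++\frac12E^+$ is the pull-back of
$-K_X$ by $f^+$. Both are nef and big, and $2A^+$ is Cartier. Moreover
\begin{equation}
h^0(Y,mA-E)=h^0\bigl(Y^+,(m-1)A^++E^+\bigr).\tag{3-4}
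\end{equation}
In Case 2 this follows from $E'\sim A-E$. In Case 1 the divisor $mA-E$
is negative on the fibres of $E'$, so $E'$ is a fixed component, and
subtracting $E'\sim A-2E$ gives (3-4).

For $m\gg0$ both sides of (3-4) are Euler characteristics. On the left
this follows from Claim 3.3 and the vanishing of the higher cohomology
of $mA$ and $\cO_E(m)$. On the right it follows from vanishing, because
$mA^++E^+$ is nef and big. Both Euler characteristics are polynomials
in the odd integer $m$, so they also agree at $m=1$:
\[
h-3=\chi(Y,A-E)=\chi(Y^+,E^+)=-\chi(Y^+,K_{Y^+}-E^+).
\]
The last equality is Serre duality. Since $-E^+$ is $f^+$-ample, the
sheaf $\cO(K_{Y^+}-E^+)$ has no higher direct images. Its direct image
is $\omega_X$, because $X$ is terminal. Therefore
$h-3=-\chi(\omega_X)=1$.
\end{proof}

\section{Determination of the baskets}

\begin{stmt}{Theorem 4.0}
Assume that $X$ is not Gorenstein, and that $h\ge3$ or $d>\frac32$.
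Then $h$, $d$ and the basket are as in one of Nos.~$3,5,6,\dots,10$ of
the table. Consequently
\begin{equation}
\sum_{m\ge0}h_mt^m=\frac{1-t^{p+q+2}}{(1-t)^3(1-t^p)(1-t^q)},\tag{4-1}
\end{equation}
where $(p,q)=(1,2),(2,2),(2,3),(2,4),(3,4),(3,5),(4,6)$ respectively.
\end{stmt}

\begin{proof}
Let $N$ be the number of points in the basket, $N_2$ the number of
those of index $2$, and $r$ the largest index. If $d>\frac32$, then
$r=2$ by Corollary 2.3. Theorem 3.0 gives $d=\frac52$ and $h=4$, and
$N=1$ by (1-1). This is No.~3.

Let $d\le\frac32$ and $h\ge3$. Then $h=3$ by (1-1). The sequence $h_m$
is non-decreasing, so Theorem 2.2 bounds $\Delta_m$. Since
$\Delta_1=2$, every non-Gorenstein point has $a=1$. Thus we may take
all $b_i=1$, and (1-1) gives
\[
d=\sum_i\Bigl(1-\frac1{r_i}\Bigr),\qquad \Delta_2=N+2,\qquad
\Delta_3=3N+2-N_2 .
\]
We compare these with (2-1).
\begin{enumerate}
\item If $r=2$, then $N=2d\le3$. These are Nos.~5, 7 and 10.
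\item If $r=3$, then $\Delta_2\le4$ gives $N\le2$, and $\Delta_3\le7$
excludes the basket $3,3$. We are left with Nos.~6 and 9.
\item If $r\ge4$, then $\Delta_2\le3$ gives $N=1$. So $\Delta_3=5$,
which forces $r=4$. This is No.~8.
\end{enumerate}
By (1-1) the Hilbert series depends only on $d$ and the basket. A
general hypersurface of degree $p+q+2$ in $\PP(1^3,p,q)$ has the listed
degree and basket [CPR], which proves (4-1).
\end{proof}

\section{Anticanonical rings and completion of the proof}

Since $X$ is prime, every member of $|-K_X|$ is a prime divisor. Thus
every non-zero element of $R_1$ is prime among the homogeneous elements
of $R$.

\begin{stmt}{Lemma 5.0}
\begin{enumerate}
\item A general member $S$ of any linear subsystem of $|-K_X|$ of
positive dimension is a K3 surface with Du Val singularities.
\item If $h=3$, then a basis $x_0,x_1,x_2$ of $R_1$ is algebraically
independent, and $\C[x_0,x_1,x_2]$ contains every homogeneous element
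of $R$ which is algebraic over it.
\item If $h=4$, then a basis of $R_1$ is algebraically independent.
\end{enumerate}
\end{stmt}

\begin{proof}
Proposition 2.1 gives $\dim V_1(F)\le1$ for all $F$. So $X$ and the
subsystem form a canonical pair. As in [Al], adjunction shows that $S$
is normal with Du Val singularities and $K_S\sim0$. Vanishing gives
$H^1(\cO_S)=0$. This proves (1).

Now take $S$ general in $|-K_X|$. Since $H^1(\cO_X)=0$, the restriction
of $|-K_X|$ to $S$ is complete. Its moving part on the minimal
resolution is a complete system $|D|$ with $h^0(D)=h-1$. By [SD],
either $D^2>0$, $h^0(D)\ge3$ and $|D|$ defines a generically finite
map, or $D$ is $h-2$ times the fibre of an elliptic fibration.

Let $h=3$. Then $|D|$ is an elliptic pencil, so $X\dashrightarrow\PP^2$
is dominant with irreducible general fibre. Hence $\C(\PP^2)$ is
algebraically closed in $\C(X)$. An element as in (2) can therefore be
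written as $g_1/g_2$ with coprime forms $g_i(x_0,x_1,x_2)$. Suppose that
$g_2$ is not constant. Then $g_1$ and $g_2$ vanish on a common prime
divisor of $X$. This divisor is mapped to a point of $\PP^2$, so it
lies in two distinct members of $|-K_X|$. This is impossible.

Let $h=4$, and suppose that $X\dashrightarrow\PP^3$ is not dominant.
Then $S$ is mapped onto a conic, so the image of $X$ is an irreducible
quadric. Its equation can be written as $\ell_1\ell_2=\ell_3\ell_4$,
with linear forms $\ell_i$ such that $\ell_1$ is proportional neither
to $\ell_3$ nor to $\ell_4$. This contradicts the primality of $\ell_1$.
\end{proof}

\begin{stmt}{Theorem 5.1}
Under the assumptions of Theorem 4.0, either $X$ is a hypersurface of
degree $p+q+2$ in $\PP(1^3,p,q)$, or $p=q=2$ and
$X=X_{3,6}\subset\PP(1^3,2^2,3)$.
\end{stmt}

\begin{proof}
Put $n=p+q+2$, so that $d=n/pq$. Choose linearly independent
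$x_0,x_1,x_2\in R_1$. By (4-1) we can choose
\[
y\in R_p\setminus\C[x_0,x_1,x_2],\qquad
z\in R_q\setminus\C[x_0,x_1,x_2,y].
\]
By Lemma 5.0, $x_0,x_1,x_2,y$ are algebraically independent. So the
subring $R'$ generated by all five elements is defined by one
irreducible relation $\Phi$, say of degree $e$. The relation involves
$z$, and $e\ge q+1$ by the choice of $z$. Comparing with (4-1), we see
that $e\le n$, and that $R'=R$ if $e=n$. Assume from now on that $e<n$.

Put $V=\Proj R'$. The degree $k$ of $X\dashrightarrow V$ equals
$[\Frac R:\Frac R']$. The ring $R$ contains a graded free $R'$-module
of rank $k$, so the growth of the Hilbert functions gives
\begin{equation}
d\ge k\cdot\cO_V(1)^3,\qquad\text{that is,}\qquad n\ge ke.\tag{5-1}
\end{equation}

Suppose that $k=1$. A general member of the pencil spanned by $x_0,x_1$
is then birational to a surface of degree at most $e$ in
$\PP(1,1,p,q)$. The canonical class of this space is $\cO(-n)$. By
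adjunction, the canonical class of the normalized surface is negative
on a general hyperplane section. So the surface is not birational to a
K3 surface, contrary to Lemma 5.0 (1).

Hence $k\ge2$, and (5-1) gives $2(q+1)\le ke\le p+q+2$. It follows that
$p=q=2$, $e=3$ and $k=2$. Write
$\Phi=\ell_1y+\ell_2z+\gamma$, where $\ell_1,\ell_2$ are linear forms
and $\gamma$ is a cubic form in $x_0,x_1,x_2$. If $\ell_1,\ell_2$ were
linearly dependent, Lemma 5.0 (2) would put a non-zero combination of
$y$ and $z$ in $\C[x_0,x_1,x_2]$. So after a change of generators
\[
\Phi=x_0y+x_1z+\lambda x_2^3 .
\]
Here $\lambda\ne0$, for otherwise $y\in x_1R_1$. Thus $x_0$ is prime in
$R'$, and $R'[x_0^{-1}]$ is a localization of a polynomial ring. By
Nagata's criterion $R'$ is factorial.

The series (4-1) is $1+t^3$ times the Hilbert series of $R'$. Choose
$w\in R_3\setminus R'$. Suppose that $w=g_1/g_2$ with coprime
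homogeneous $g_i\in R'$, and put $j=\deg g_2\ge1$. Then
$R'[w]\simeq R'[T]/(g_2T-g_1)$, so $\Proj R'[w]$ has degree $(j+3)/4$.
The first inequality of (5-1), applied to $R'[w]$, gives
$\frac32\ge(j+3)/2$, which is false. Hence $w\notin\Frac R'$, and the
Hilbert series shows that $R=R'\oplus R'w$. The relations of $R$ are
therefore $\Phi$ and one monic quadratic equation for $w$, of degree
$6$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The Gorenstein case is Corollary 2.4. The non-Gorenstein case follows
from Theorems 4.0 and 5.1. For the converse, see [IPu] for No.~1, [IM]
for No.~2, [Is] for No.~4, and [CPR] for the others.
\end{proof}

\begin{stmt}{Corollary 5.2}
The degrees $\ge\frac32$ of birationally rigid prime $\Q$-Fano
$3$-folds are exactly $\frac32,2,\frac52,4,6$. A non-Gorenstein one of
degree $>\frac32$ is a quintic in $\PP(1^4,2)$.
\end{stmt}

\begin{proof}
Read off Nos.~1--5 of the table.
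\end{proof}

\end{document}
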